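\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{\mathsf d}
\newcommand{\ve}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}\,}

\begin{document}

\title[An isodiametric inequality in high dimension]{An isodiametric inequality in high dimension \\ for manifolds with non-negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Bishop's inequality, a closed $n$-dimensional Riemannian manifold with non-negative Ricci curvature and diameter $D$ has volume at most $\omega_n D^n$, the volume of a Euclidean ball of radius $D$. We prove that this bound can be improved by a factor tending to infinity with the dimension: the volume is at most $C(\log n)^{-c}\,\omega_n D^n$, where $c,C>0$ are absolute constants. No assumption is made on topology, holonomy or sectional curvature.

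For flat tori the statement says that lattice coverings by equal balls have unbounded density, so the result is a Riemannian counterpart, with a weaker rate, of a theorem of Coxeter, Few and Rogers. Flat tori also show that the factor gained cannot exceed a multiple of $n^2$. The statement is false if the diameter is replaced by the radius.
\end{abstract}

\maketitle

\section{Introduction}

The isodiametric problem in comparison geometry asks how large the volume of a closed manifold can be, given its diameter and a lower curvature bound. This note deals with closed connected Riemannian manifolds $(M^n,g)$ with $\Ric\ge 0$. Such a manifold coincides with the closed ball of radius $D=\diam(M)$ around any of its points, so the Bishop--Gromov theorem gives
\begin{equation}\label{E:Bishop}
\vol(M)\le \omega_n D^n,
\end{equation}
where $\omega_n$ is the volume of the unit ball of $\R^n$. The proof of \eqref{E:Bishop} looks at $M$ from a single point, whereas the diameter constrains all pairs of points. The question of how much can be gained from this goes back, for convex surfaces, to Alexandrov. For manifolds with a lower Ricci bound in any dimension it is the starting point of the recent paper of Lai and Sun \cite{LS}. It concerns the constants
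$$
\mathfrak v_n:=\sup\left\{\frac{\vol(M)}{\omega_n\,\diam(M)^n}\ \colon\ M^n \text{ closed and connected},\ \Ric\ge0\right\}\le 1 .
$$

\subsection{The isodiametric inequality}

Our main result is that \eqref{E:Bishop} is off by an unbounded factor.

\begin{theorem}[Theorem \ref{T:main}]\label{T:intro}
There are absolute constants $c,C>0$ such that every closed connected Riemannian manifold $(M^n,g)$, $n\ge2$, with $\Ric\ge0$ satisfies
$$
\vol(M)\le \frac{C}{(\log n)^{c}}\;\omega_n\,\diam(M)^n .
$$
\end{theorem}

For a flat torus $\R^n/\Lambda$ the diameter is the covering radius of $\Lambda$, and $\omega_nD^n/\vol(M)$ is the density of the associated covering of $\R^n$ by balls. Ordentlich, Regev and Weiss \cite{ORW} proved that there are lattices for which this density is at most $Cn^2$. Together with Theorem \ref{T:intro} this gives the following.

\begin{corollary}
For every $n\ge2$ it holds $c\,n^{-2}\le\mathfrak v_n\le C(\log n)^{-c}$. In particular $\mathfrak v_n\to0$ as $n\to\infty$.
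\end{corollary}

\begin{remark}
The theorem does not determine the order of decay of $\mathfrak v_n$. On flat tori the ratio is at most $C/n$ by the theorem of Coxeter, Few and Rogers \cite{CFR}, and we do not know whether a polynomial rate holds in general. The constants are not optimized and give no information in low dimension.
\end{remark}

\subsection{Earlier work}

In dimension two, Alexandrov conjectured that a convex surface has area at most $\pi D^2/2$, half of the bound \eqref{E:Bishop}. After partial results, starting with Calabi and Cao \cite{CC}, a proof has been presented by Tseng \cite{Ts}.

The work closest to ours is that of Lai and Sun \cite{LS}. In every dimension they bound the volume in terms of the density on the diagonal of a coupled random walk. They estimate this density for oriented surfaces and for non-flat hyperk\"ahler four-manifolds, and in the latter case they improve \eqref{E:Bishop} by a factor of two. We refer to their introduction for further history. We are not aware of an earlier estimate keeping $\mathfrak v_n$ away from $1$ uniformly in $n$.

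The situation is different for the radius $\min_x\max_y \sfd(x,y)$. Grove and Petersen \cite{GP} showed that the corresponding version of \eqref{E:Bishop} is optimal in every dimension, even under non-negative sectional curvature. A proof of Theorem \ref{T:intro} must therefore use more than one base point.

\subsection{The method}

Let $D=1$ and suppose that $\theta=\vol(M)/\omega_n$ is not too small. Consider the heat kernel $p_t(x,y)$ at time $t=2/(5n)$. The diameter bound gives a lower bound for $p_t$ at \emph{every} pair of points, and Section \ref{S:moment} shows that at a \emph{typical} pair $p_t$ exceeds this bound only by a power of $1/\theta$.

Now move $y$ by a Brownian motion for a time of order $n^{-2}$. By the semigroup property, $p_t(x,\cdot)$ is a mixture of heat kernels centred at intermediate points, and along the motion each of these is an exponential martingale. The Hessian estimate of Section \ref{S:Hessian} implies that the covariances of these martingales are almost constant in time. In Section \ref{S:mixture} we prove that a mixture of this kind cannot both have small fractional moments and respect the lower bound. The moment bound forces most of the martingales to have a substantial component along a few directions. Damping the Brownian motion in these directions then pushes the heat kernel below its lower bound. The conclusion is drawn in Section \ref{S:proof}.

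The geometric inputs are the estimates of Cheeger--Yau \cite{CY}, Li--Yau \cite{LY}, Hamilton \cite{Ha} and Ni \cite{Ni}. The probabilistic part borrows two ideas, although no theorem, from other fields. Finding an uncovered point by keeping many Gaussian functionals small is in the spirit of \v Sid\'ak's inequality \cite{Si}; Gaussian correlation has been applied to sphere coverings by Hoehner and Kur \cite{HK}. The splitting of a covariance into a part of low rank and a diffuse part is modelled on the Dovbysh--Sudakov representation used for spin glasses, see \cite{Pa}.

\section{Prerequisites}\label{S:pre}

Throughout, $(M^n,g)$ is closed and connected, $\Ric\ge0$, and the metric is rescaled so that $\diam(M)=1$. We write $\sfd$ for the distance, $dy$ for the Riemannian volume element, $\mm=\vol/\vol(M)$ for the normalized volume, and
$$
\theta:=\frac{\vol(M)}{\omega_n}\in(0,1],\qquad t:=\frac{2}{5n}.
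$$
Except in Section \ref{S:mixture}, the letters $c,C$ denote positive absolute constants whose value may change from line to line.

\subsection{Heat kernel estimates}

Let $P_s=e^{s\Delta}$ be the heat semigroup, $p_s(x,y)$ its kernel, and $G_s(r):=(4\pi s)^{-n/2}e^{-r^2/4s}$. Define the symmetric function $f_s(x,y)$ by
$$
p_s=(4\pi s)^{-n/2}e^{-f_s}.
$$
Spatial derivatives always act on the second variable. Set
$$
Q:=\frac{n}{2s}-\Delta f,\qquad w:=s\big(2Q+|\nabla f|^2\big)-f,\qquad B:=|\Hess f|^2+\Ric(\nabla f,\nabla f).
$$
The heat equation and Bochner's formula give
\begin{equation}\label{E:evolution}
\partial_s f=-Q-|\nabla f|^2,\qquad (\partial_s-\Delta)(p\,Q)=p\Big(2B-\frac{n}{2s^2}\Big).
\end{equation}

The next theorem collects the known results that we need. Short proofs of $ii)$ and $v)$ are included in the Appendix.

\begin{theorem}\label{T:known}
The following hold for all $x,y,z\in M$ and $s>0$.
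\begin{itemize}
\item[$i)$] {\rm (\cite{CY})} $p_s(x,y)\ge G_s(\sfd(x,y))$, that is $f_s\le \sfd^2/4s$.
\item[$ii)$] For every $r\ge0$,
$\ \int_{\{\sfd(x,\cdot)> r\}}p_s(x,y)\,dy\le n\omega_n\int_r^\infty G_s(a)\,a^{n-1}\,da$.
\item[$iii)$] {\rm (\cite{LY})} $Q\ge0$, and for $0<s_0<s$
$$
p_{s_0}(x,z)\le p_s(x,y)\Big(\frac{s}{s_0}\Big)^{n/2}\exp\Big(\frac{\sfd(y,z)^2}{4(s-s_0)}\Big).
$$
\item[$iv)$] {\rm (\cite{Ni})} $s(2\Delta f-|\nabla f|^2)+f-n\le0$, that is $w\ge0$.
\item[$v)$] {\rm (\cite{Ha})} If $u$ solves the heat equation on $[0,s]\times M$ and $0<u\le A$, then at time $s$
$$
s\big(\Delta\log u+2|\nabla\log u|^2\big)\le n+4\log(A/u).
$$
\end{itemize}
\end{theorem}

\begin{lemma}\label{L:bounds}
For $s\in[t/8,t]$ it holds $Q+|\nabla f|^2\le Cn^2$ on $M\times M$.
\end{lemma}

\begin{proof}
Fix $x$ and apply $v)$ to $u(r,\cdot)=p_{t/16+r}(x,\cdot)$ at time $r=s-t/16\ge t/16$, with $A=\max p_{t/16}(x,\cdot)$. By $iii)$ and $\diam(M)=1$ we have $A\le e^{Cn}p_s(x,y)$ for all $y$. Hence $-\Delta f+2|\nabla f|^2\le Cn/t$, and $n/2s\le Cn^2$.
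\end{proof}

\subsection{Brownian motion}

We denote by $(X_\tau)_{\tau\ge0}$ the diffusion on $M$ with generator $n^{-2}\Delta$, and by $\E_y$ the expectation when $X_0=y$. Thus $X_\tau$ has density $p_{\tau/n^2}(y,\cdot)$, and $\mm$ is invariant. Let $U_\tau:\R^n\to T_{X_\tau}M$ be the stochastic parallel transport of a fixed orthonormal frame at $y$. There is a standard Brownian motion $W$ in $\R^n$ such that, for smooth $h(s,z)$ and $\tau<n^2\sigma$,
\begin{equation}\label{E:Ito}
d\,h\big(\sigma-\tau/n^2,X_\tau\big)=\frac1{n^2}(\Delta-\partial_s)h\;d\tau+\frac{\sqrt2}{n}\,\big\langle U_\tau^{-1}\nabla h,\,dW_\tau\big\rangle ;
\end{equation}
see for instance \cite{Hs}.

\section{A fractional moment of the heat kernel}\label{S:moment}

Consider the ratio
$$
Z_s(x,y):=\frac{p_s(x,y)}{G_s(1)} .
$$
By Theorem \ref{T:known} $i)$ and the diameter bound, $Z_s\ge1$ everywhere. In this section we show that $Z_s$ is typically not much larger.

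\begin{proposition}\label{P:moment}
For every $x\in M$ and $s\in[19t/20,t]$,
$$
\int_M Z_s(x,y)^{3/4}\,\mm(dy)\le \frac C\theta .
$$
\end{proposition}

\begin{proof}
Put $\ell:=1/(2ns)\in[5/4,25/19]$ and $\beta:=n(\ell-1)+1$. For $j=0,\dots,n-1$ let $r_j:=1-(j+1)/n$ and
$$
S_j:=\{y\colon r_j<\sfd(x,y)\le r_j+1/n\}.
$$
These sets cover $M\setminus\{x\}$, and Bishop's inequality gives $\vol(S_j)\le\omega_n(1-j/n)^n\le\omega_ne^{-j}$.

For $a>0$ we have $(1-a^2)/4s\le n\ell(1-a)$ and $a^{n-1}\le e^{(n-1)(a-1)}$. Hence Theorem \ref{T:known} $ii)$ yields
$$
\int_{S_j}Z_s\,dy\le n\omega_n\int_{r_j}^\infty e^{\beta(1-a)}\,da=\frac{n\omega_n}{\beta}\,e^{\beta(j+1)/n}\le C\omega_n\,e^{(\ell-1)j}.
$$
By H\"older's inequality,
$$
\int_{S_j}Z_s^{3/4}\,dy\le C\omega_n\,e^{\frac34(\ell-1)j-\frac14 j}=C\omega_n\,e^{(\frac34\ell-1)j}\le C\omega_n\,e^{-j/76}.
$$
Summing over $j$ and dividing by $\vol(M)=\theta\omega_n$ gives the result.
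\end{proof}

\section{Hessian estimates}\label{S:Hessian}

We need to bound $B$ at pairs of points whose distance is much larger than the heat kernel itself would choose. To reach such pairs we multiply the kernel by a weight.

\subsection{A weighted heat kernel}

For $s\in(0,t]$ define
$$
\alpha(s):=\frac{s}{s+4t},\qquad \psi_s:=(1-\alpha)^{n/2}e^{\alpha f_s},\qquad
\rho_s:=p_s\,\psi_s=\Big(\frac{1-\alpha}{4\pi s}\Big)^{n/2}e^{-(1-\alpha)f_s}.
$$
Both $\psi_s$ and $\rho_s$ are symmetric functions on $M\times M$. Note that $s\alpha'=\alpha(1-\alpha)$ and $1-\alpha(t)=4/5=2nt$.

\begin{lemma}\label{L:weight}
Let $J:=2\alpha^2Q+\alpha' w\ge0$. Then $(\partial_s+\Delta)\psi=-J\psi$. Moreover, for all $x,y\in M$ and $s\in(0,t]$:
\begin{itemize}
\item[$i)$] $P_{t-s}\big[\psi_t(x,\cdot)\big]\le\psi_s(x,\cdot)$;
\item[$ii)$] $\int_M\rho_s(x,y)\,dy\le1$ and $\int_0^t\!\int_M\rho_s J\,dy\,ds\le1$;
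\item[$iii)$] $1/\vol(M)\le C\sqrt n\,\theta^{-1}\rho_t(x,y)$.
\end{itemize}
\end{lemma}

\begin{proof}
Using \eqref{E:evolution} and $\Delta f=n/2s-Q$,
\begin{align*}
\frac{(\partial_s+\Delta)\psi}{\psi}&=-\frac{n\alpha}{2s}+\alpha'f+\alpha(\partial_sf+\Delta f)+\alpha^2|\nabla f|^2\\
&=\alpha'f-2\alpha Q-\alpha(1-\alpha)|\nabla f|^2 .
\end{align*}
Since $\alpha'f=\alpha(1-\alpha)(2Q+|\nabla f|^2)-\alpha'w$, the right hand side equals $-J$. By Theorem \ref{T:known} $iii)$ and $iv)$, $J\ge0$. Therefore $r\mapsto P_{r-s}\psi_r$ is non-increasing on $[s,t]$, which gives $i)$.

Next, $\frac{d}{ds}\int\rho_s\,dy=-\int\rho_sJ\,dy$. By Theorem \ref{T:known} $i)$ we have $\psi_s\le\exp(\sfd^2/16t)$, so $\limsup_{s\downarrow0}\int\rho_s\,dy\le1$. This proves $ii)$.

Finally $f_t\le1/4t$ and $1-\alpha(t)=2nt$ give $\rho_t\ge(n/2\pi e)^{n/2}$. By Stirling's formula $\omega_n(n/2\pi e)^{n/2}\ge c/\sqrt n$, and $iii)$ follows.
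\end{proof}

\begin{lemma}\label{L:Bochner}
For every $q\in M$,
$$
\int_{t/5}^{t/2}\!\int_M \rho_s(q,y)\,B_s(q,y)\,dy\,ds\le Cn^2 .
$$
\end{lemma}

\begin{proof}
Choose $\chi\in C_c^\infty((t/8,t))$ with $0\le\chi\le1$, $\chi=1$ on $[t/5,t/2]$ and $|\chi'|\le Cn$. Multiply the second identity in \eqref{E:evolution} by $\chi\psi$ and integrate by parts in space and time:
$$
2\iint\chi\,\rho\,B\,dy\,ds=\iint\rho\Big(\frac{n\chi}{2s^2}-\chi'Q+\chi\,QJ\Big)\,dy\,ds .
$$
On the support of $\chi$ we have $0\le Q\le Cn^2$ by Lemma \ref{L:bounds}. The first two terms in the bracket are thus at most $Cn^3$, and they are integrated over a time interval shorter than $1/n$. By Lemma \ref{L:weight} $ii)$, each of the three terms contributes at most $Cn^2$.
\end{proof}

\subsection{Intermediate points of a typical pair}

For $x,y\in M$ and $\sigma\in[t/4,t/2]$ consider the probability measure
$$
\pi^\sigma_{x,y}(dq):=\frac{p_{t-\sigma}(x,q)\,p_\sigma(q,y)}{p_t(x,y)}\,dq .
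$$
For $0\le T\le n/50$, so that $T/n^2\le t/20$, put
$$
\mathcal H_T(x,y,\sigma):=\frac1{n^4}\int_M\E_y\Big[\int_0^T B_{\sigma-\tau/n^2}(q,X_\tau)\,d\tau\Big]\,\pi^\sigma_{x,y}(dq).
$$
The next proposition is where the average over the base point $x$ is needed.

\begin{proposition}\label{P:Hessian}
Let $x,y,\sigma$ be independent, with $x,y$ distributed according to $\mm$ and $\sigma$ uniform in $[t/4,t/2]$. Then the mean of $\mathcal H_T(x,y,\sigma)$ is at most $Ce^{CT}\theta^{-1}n^{-1/2}$.
\end{proposition}

\begin{proof}
Fix $\sigma$, let $q$ have conditional law $\pi^\sigma_{x,y}$, and let $X$ start from $y$, conditionally independent of $(x,q)$.

\medskip
{\bf Step 1: the law of $(q,y)$.} By Lemma \ref{L:weight} $iii)$ and $i)$,
$$
\int_M\frac{p_{t-\sigma}(x,q)}{p_t(x,y)}\,\mm(dx)\le\frac{C\sqrt n}\theta\int_Mp_{t-\sigma}(q,x)\,\psi_t(y,x)\,dx\le\frac{C\sqrt n}\theta\,\psi_\sigma(y,q).
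$$
Since $\psi_\sigma$ is symmetric and $\mm(dy)\,dq=\mm(dq)\,dy$, the law of $(q,y)$ is bounded by
$$
C\sqrt n\,\theta^{-1}\,\rho_\sigma(q,y)\,\mm(dq)\,dy .
$$

\medskip
{\bf Step 2: the law of $(q,X_\tau)$.} For $s\in[t/8,t]$, Lemma \ref{L:bounds} and the bounds $f\le1/4s$, $0\le\alpha'\le1/4s$ give
$$
\frac{\Delta\rho}{\rho}\le Q+|\nabla f|^2\le Cn^2,\qquad
\partial_s\log\rho\le\alpha'f+Q+|\nabla f|^2\le Cn^2 .
$$
Let $u=\tau/n^2\le t/20$. The first inequality implies $P_u[\rho_\sigma(q,\cdot)]\le e^{C\tau}\rho_\sigma(q,\cdot)$, and the second one implies $\rho_\sigma\le e^{C\tau}\rho_{\sigma-u}$. Hence the law of $(q,X_\tau)$ is bounded by
$$
C\sqrt n\,\theta^{-1}e^{C\tau}\,\rho_{\sigma-u}(q,z)\,\mm(dq)\,dz .
$$

\medskip
{\bf Step 3.} Now average over $\sigma$, whose density is $4/t=10n$. Since $\sigma-u\in[t/5,t/2]$ and $B\ge0$, Lemma \ref{L:Bochner} shows that the mean of $B_{\sigma-u}(q,X_\tau)$ is at most $C\theta^{-1}e^{C\tau}n^{7/2}$. It remains to divide by $n^4$ and integrate in $\tau$.
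\end{proof}

\section{Mixtures of exponential martingales}\label{S:mixture}

This section is purely probabilistic. Fix $C_0\ge1$ and $\mu>0$. Here $C$ denotes constants depending only on $C_0$ and $\mu$; in particular they do not depend on $n$.

Let $W$ be a standard Brownian motion in $\R^n$ and let $(I,\pi)$ be a probability space. For $q\in I$ let $e_\tau(q)$ be an adapted $\R^n$-valued process, continuous in $\tau$ and jointly measurable. Assume that $|e_\tau(q)|^2\le C_0$ and that $e_0(q)$ is deterministic. Define
$$
L^q_\tau:=\exp\Big(\int_0^\tau\langle e_r(q),dW_r\rangle-\frac12\int_0^\tau|e_r(q)|^2dr\Big),\qquad N_\tau:=\int_IL^q_\tau\,\pi(dq).
$$
Then $\E L^q_\tau=1$ and $\E(L^q_\tau)^2\le e^{C_0\tau}$. We also set
$$
\Gamma_\tau(q,q'):=\langle e_\tau(q),e_\tau(q')\rangle,\qquad \delta_\tau(q,q'):=|\Gamma_\tau(q,q')-\Gamma_0(q,q')|\le2C_0 .
$$

\begin{proposition}\label{P:mixture}
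Let $\lambda\ge4$, $\tau_1:=\frac8\mu\log\lambda$ and $\tau_2:=\frac{100}\mu\log\lambda$. Suppose that
\begin{equation}\label{E:hyp}
N_{\tau_1}\ge4\lambda^{-9}\ \text{ almost surely},\qquad \E\,N_{\tau_2}^{3/4}\le\lambda^{-74}.
\end{equation}
Then
$$
\ve:=\iint\E\int_0^{\tau_2}\delta_\tau(q,q')\,d\tau\;\pi(dq)\,\pi(dq')\ \ge\ \exp(-\lambda^C).
$$
\end{proposition}

\begin{proof}
Any factor of the form $Ce^{C\tau_2}$ is at most $\lambda^C$. We may assume that $\ve$ is smaller than any fixed negative power of $\lambda$, since otherwise there is nothing to prove.

Let $\Sigma:=\int e_0(q)\otimes e_0(q)\,\pi(dq)$, a non-negative symmetric matrix of trace at most $C_0$. Put $A:=C_0\tau_2^2e^{2C_0\tau_2}\le\lambda^C$. Let $a_1,\dots,a_K$ be the eigenvalues of $\Sigma$ that are at least $1/A$, let $u_1,\dots,u_K$ be corresponding orthonormal eigenvectors, and let $\Pi$ be the orthogonal projection onto their span. Then $K\le C_0A\le\lambda^C$. The vectors $e^\perp(q):=e_0(q)-\Pi e_0(q)$ satisfy
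\begin{equation}\label{E:diffuse}
\iint\langle e^\perp(q),e^\perp(q')\rangle^2\,\pi(dq)\,\pi(dq')=\mathrm{tr}\big((\Sigma-\Pi\Sigma)^2\big)\le \frac{C_0}A .
\end{equation}
Finally let
$$
S:=\{q\in I\colon|\Pi e_0(q)|^2\le5\mu/2\}.
$$

\medskip
{\bf Step 1: $\pi(S)\le\lambda^{-9}$.} In this step $\tau=\tau_2$. We have
$$
L^q_\tau L^{q'}_\tau=\tilde L_\tau\exp\Big(\int_0^\tau\Gamma_r(q,q')\,dr\Big),
$$
where $\tilde L$ is the exponential martingale with integrand $e_r(q)+e_r(q')$. Since $\E\tilde L_\tau=1$ and $|\Gamma_r|\le C_0$,
$$
\E\big[L^q_\tau L^{q'}_\tau\big]\le e^{\tau\Gamma_0(q,q')}+e^{C_0\tau}\,\E\Big[\tilde L_\tau\int_0^\tau\delta_r(q,q')\,dr\Big].
$$
Using $\E\tilde L_\tau^2\le e^{4C_0\tau}$, $\delta_r\le 2C_0$ and the Cauchy--Schwarz inequality, the integral of the last term against $\pi\otimes\pi$ is at most $\lambda^C\sqrt\ve$.

For $q,q'\in S$ it holds $\Gamma_0(q,q')\le5\mu/2+\langle e^\perp(q),e^\perp(q')\rangle$. By \eqref{E:diffuse} and the choice of $A$,
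$$
\iint_{S\times S}e^{\tau\Gamma_0}\,d\pi\,d\pi\le e^{5\mu\tau/2}\Big(1+\tau e^{C_0\tau}\sqrt{C_0/A}\Big)=2\lambda^{250}.
$$
So the random variable $N^S:=\int_SL^q_\tau\,\pi(dq)\le N_\tau$ has mean $\pi(S)$, and its second moment is at most $2\lambda^{250}+\lambda^C\sqrt\ve\le3\lambda^{250}$. H\"older's inequality and \eqref{E:hyp} give
$$
\pi(S)^5\le\big(\E\,(N^S)^{3/4}\big)^4\;\E\,(N^S)^2\le3\lambda^{-296+250}\le\lambda^{-45}.
$$

\medskip
{\bf Step 2: an approximate Brownian motion in $\R^K$.} From now on $\tau=\tau_1$. For $\zeta\in\R^K$ put
$$
g_\zeta(q):=\sum_{k=1}^K\frac{\zeta_k}{a_k}\langle e_0(q),u_k\rangle,\qquad v^\zeta_r:=\int_Ig_\zeta(q)\,e_r(q)\,\pi(dq).
$$
Then $|g_\zeta|\le A\sqrt{C_0}\,|\zeta|$ and $v_0^\zeta=\sum_k\zeta_ku_k$. As $v^\zeta$ is linear in $\zeta$, there is an $\R^K$-valued martingale $Y$ with $\langle\zeta,Y_r\rangle=\int_0^r\langle v^\zeta_s,dW_s\rangle$. By the definition of $v^\zeta$,
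\begin{equation}\label{E:errors}
\begin{aligned}
\big|\,|v^\zeta_r|^2-|\zeta|^2\big|&\le\lambda^C|\zeta|^2\iint\delta_r\,d\pi\,d\pi,\\
\big|\langle v_r^\zeta,e_r(q)\rangle-\langle v_0^\zeta,e_0(q)\rangle\big|&\le\lambda^C|\zeta|\int\delta_r(q,q')\,\pi(dq').
\end{aligned}
\end{equation}
Let $\kappa(q,\zeta):=i\langle v^\zeta_0,e_0(q)\rangle-|\zeta|^2/2$ and consider
$$
F_r:=L^q_r\exp\big(i\langle\zeta,Y_r\rangle+(\tau-r)\,\kappa(q,\zeta)\big),\qquad 0\le r\le\tau .
$$
Then $|F_r|\le L^q_r$. By It\^o's formula, $F$ is the sum of a square integrable martingale and of a process with derivative
$$
F_r\Big(i\langle v_r^\zeta,e_r(q)\rangle-\tfrac12|v_r^\zeta|^2-\kappa(q,\zeta)\Big).
$$
Take expectations and integrate in $q$. Using \eqref{E:errors}, $\E(L_r^q)^2\le e^{C_0r}$ and the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{E:char1}
\Big|\E\big[N_\tau\,e^{i\langle\zeta,Y_\tau\rangle}\big]-\int_Ie^{\tau\kappa(q,\zeta)}\,\pi(dq)\Big|\le\lambda^C(1+|\zeta|^2)\sqrt\ve .
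\end{equation}
The same computation without the factor $L^q$ gives
\begin{equation}\label{E:char2}
\Big|\E\,e^{i\langle\zeta,Y_\tau\rangle}-e^{-\tau|\zeta|^2/2}\Big|\le\lambda^C|\zeta|^2\sqrt\ve .
\end{equation}

\medskip
{\bf Step 3: damping $Y$.} Average \eqref{E:char1} and \eqref{E:char2} over a centred Gaussian vector $\zeta$ with covariance $(9/\tau)\,\mathrm{Id}$. The mean of $|\zeta|^2$ is $9K/\tau\le\lambda^C$, and the mean of $e^{i\langle\zeta,Y_\tau\rangle}$ is the positive random variable
$$
R:=\exp\big(-9|Y_\tau|^2/2\tau\big).
$$
The means of $e^{-\tau|\zeta|^2/2}$ and $e^{\tau\kappa(q,\zeta)}$ are, respectively,
$$
10^{-K/2}\qquad\text{and}\qquad10^{-K/2}\exp\Big(-\frac9{20}\,\tau\,|\Pi e_0(q)|^2\Big).
$$
For $q\notin S$ the last exponential is at most $e^{-9\mu\tau/8}=\lambda^{-9}$. Together with Step 1 this gives
$$
\E[R\,N_\tau]\le2\lambda^{-9}\,10^{-K/2}+\lambda^C\sqrt\ve,\qquad \E R\ge10^{-K/2}-\lambda^C\sqrt\ve .
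$$
On the other hand, $\E[R\,N_\tau]\ge4\lambda^{-9}\,\E R$ by \eqref{E:hyp}. Hence $\sqrt\ve\ge\lambda^{-C}10^{-K/2}$, and we conclude by recalling that $K\le\lambda^C$.
\end{proof}

\section{Proof of the isodiametric inequality}\label{S:proof}

\subsection{The heat kernel as a mixture}

Fix $x,y\in M$ and $\sigma\in[t/4,t/2]$, and let $X_0=y$. We apply the previous section with $I=M$, $\pi=\pi^\sigma_{x,y}$ and
$$
e_\tau(q):=\frac{\sqrt2}n\,U_\tau^{-1}\,\nabla\log p_{\sigma-\tau/n^2}(q,X_\tau),\qquad0\le\tau\le n/50 .
$$
By Lemma \ref{L:bounds}, $|e_\tau(q)|^2\le C_0$ for an absolute constant $C_0$. The function $\varphi=\log p_s(q,\cdot)$ satisfies $(\Delta-\partial_s)\varphi=-|\nabla\varphi|^2$. Hence \eqref{E:Ito} gives $L^q_\tau=p_{\sigma-\tau/n^2}(q,X_\tau)/p_\sigma(q,y)$, and by the semigroup property
\begin{equation}\label{E:N}
N_\tau=\frac{p_{t-\tau/n^2}(x,X_\tau)}{p_t(x,y)}=\frac{Z_{t-\tau/n^2}(x,X_\tau)}{Z_t(x,y)}\cdot\frac{G_{t-\tau/n^2}(1)}{G_t(1)} .
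\end{equation}

\begin{lemma}\label{L:Gram}
For $0\le T\le n/50$,
$$
\iint\E_y\int_0^T\delta_\tau(q,q')\,d\tau\;\pi(dq)\,\pi(dq')\le C(1+T)^2\sqrt{\mathcal H_T(x,y,\sigma)} .
$$
\end{lemma}

\begin{proof}
Fix $q,q'$. Let $\varphi=\log p_s(q,\cdot)$ and $\varphi'=\log p_s(q',\cdot)$, and denote by $B,B'$ the corresponding functions $B_s(q,\cdot)$, $B_s(q',\cdot)$. For $h:=\langle\nabla\varphi,\nabla\varphi'\rangle$, Bochner's formula gives
$$
(\Delta-\partial_s)h=2\langle\Hess\varphi,\Hess\varphi'\rangle+2\,\Ric(\nabla\varphi,\nabla\varphi')-2\,(\Hess\varphi+\Hess\varphi')(\nabla\varphi,\nabla\varphi').
$$
Since $\Ric\ge0$ and $|\nabla\varphi|,|\nabla\varphi'|\le Cn$, it follows that
$$
|(\Delta-\partial_s)h|\le B+B'+Cn^2\sqrt{B+B'},\qquad|\nabla h|^2\le Cn^2(B+B').
$$
Now $\Gamma_\tau(q,q')=2n^{-2}h(\sigma-\tau/n^2,X_\tau)$. Let $b_\tau:=n^{-4}(B+B')$, evaluated at the same point. By \eqref{E:Ito}, $\Gamma_\tau(q,q')$ has drift at most $C(b_\tau+\sqrt{b_\tau})$ in absolute value, and its quadratic variation grows at rate at most $Cb_\tau$. With $H(q,q'):=\E_y\int_0^Tb_\tau\,d\tau$ we deduce that, for $\tau\le T$,
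$$
\E_y\,\delta_\tau(q,q')\le CH+C(1+\sqrt T)\sqrt H .
$$
As $\delta_\tau\le2C_0$, the term $CH$ can be absorbed in the second one. The claim follows from $\iint H\,d\pi\,d\pi=2\mathcal H_T(x,y,\sigma)$ and Jensen's inequality.
\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{T:main}
There are absolute constants $c,C>0$ such that, for every $n\ge2$, every closed connected $n$-dimensional Riemannian manifold with $\Ric\ge0$ and diameter $1$ satisfies $\theta\le C(\log n)^{-c}$.
\end{theorem}

\begin{proof}
Since $\theta\le1$, we may assume that $n$ is larger than an absolute constant. We may also assume $\theta\ge1/\log n$, as otherwise the claim holds with any $c\le1$. Set
$$
\mu:=\frac5{16},\qquad\lambda:=C_1\theta^{-2},\qquad\tau_1:=\frac8\mu\log\lambda,\qquad\tau_2:=\frac{100}\mu\log\lambda,
$$
where the absolute constant $C_1\ge4$ is fixed in Step 2. For $n$ large we have $\tau_2\le\sqrt n\le n/50$.

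\medskip
{\bf Step 1: choice of $x,y,\sigma$.} Take $x,y,\sigma$ at random as in Proposition \ref{P:Hessian}. Since $\mm$ is invariant, $(x,X_\tau)$ has law $\mm\otimes\mm$ for every $\tau$. We apply Proposition \ref{P:moment} at the times $t$ and $t-\tau_2/n^2$, and Proposition \ref{P:Hessian} with $T=\tau_2$. By Markov's inequality, there is a triple $(x,y,\sigma)$ for which
\begin{equation}\label{E:good}
Z_t(x,y)^{3/4}\le\frac C\theta,\qquad\E_y\,Z_{t-\tau_2/n^2}(x,X_{\tau_2})^{3/4}\le\frac C\theta,\qquad\mathcal H_{\tau_2}(x,y,\sigma)\le\frac{Ce^{C\tau_2}}{\theta\sqrt n},
\end{equation}
with constants not depending on $C_1$. We fix this triple.

\medskip
{\bf Step 2: verification of \eqref{E:hyp}.} The function
$$
\partial_s\log G_s(1)=\frac1{4s^2}-\frac n{2s}
$$
equals $\mu n^2$ at $s=t$, and its derivative is bounded by $Cn^3$ on $[19t/20,t]$. Therefore
$$
c\,e^{-\mu\tau}\le\frac{G_{t-\tau/n^2}(1)}{G_t(1)}\le C\,e^{-\mu\tau}\qquad\text{for }0\le\tau\le\sqrt n .
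$$
Recall that $Z_s\ge1$ everywhere. From \eqref{E:N} and \eqref{E:good} we obtain, almost surely,
$$
N_{\tau_1}\ge c\,\theta^{4/3}e^{-\mu\tau_1}=c\,\theta^{4/3}\lambda^{-8},
$$
and also
$$
\E_y\,N_{\tau_2}^{3/4}\le C\theta^{-1}e^{-3\mu\tau_2/4}=C\theta^{-1}\lambda^{-75}.
$$
Thus \eqref{E:hyp} holds once $C_1$ is a sufficiently large absolute constant.

\medskip
{\bf Step 3.} Combining Proposition \ref{P:mixture}, Lemma \ref{L:Gram} and the last bound in \eqref{E:good}, we get
$$
\exp(-\lambda^C)\le\ve\le\lambda^C\,n^{-1/4}.
$$
Hence $\log n\le\lambda^C$, for a larger absolute constant $C$. Since $\lambda=C_1\theta^{-2}$, this is the claim.
\end{proof}

Theorem \ref{T:intro} follows by scaling.

\section*{Appendix}

We give the proofs of the two standard facts $ii)$ and $v)$ of Theorem \ref{T:known}.

\medskip
\emph{Proof of $ii)$.} Let $\phi:[0,\infty)\to[0,1]$ be smooth, non-decreasing and constant near $0$. Let $v(s,|z|)$ be the bounded solution of the heat equation in $\R^n$ with initial datum $\phi(|z|)$. It is non-decreasing in $|z|$. By Laplacian comparison, $v(s,\sfd(x,\cdot))$ is then a distributional supersolution of the heat equation on $M$. Hence $P_s[\phi(\sfd(x,\cdot))](x)\le v(s,0)$, and we let $\phi$ increase to the indicator function of $(r,\infty)$.

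\medskip
\emph{Proof of $v)$.} Write $a=\Delta\log u$, $b=|\nabla\log u|^2$ and $\Box=\partial_s-\Delta$. Then $u(a+2b)=\Delta u+|\nabla u|^2/u$, and Bochner's formula gives
$$
\Box\big(u(a+2b)\big)\le-\frac2n\,u\,a^2,\qquad\Box\big(u\log(A/u)\big)=u\,b .
$$
Hence $F:=s\,u\,(a+2b)-u\,\big(n+4\log(A/u)\big)$ satisfies
$$
\Box F\le u\Big(a-2b-\frac{2s}n\,a^2\Big).
$$
Consider a point where $F>0$, so that $a+2b>n/s$. If $a\le2b$, the right hand side is non-positive. If $a>2b$, then $a>n/2s$ and the right hand side is again non-positive. Since $F<0$ at $s=0$, the maximum principle gives $F\le0$.

\end{document}
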